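\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\renewcommand{\S}{\mathbb{S}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\left|#1\right|}
\newcommand{\norm}[1]{\left\|#1\right\|}
\newcommand{\jap}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator*{\esssup}{ess\,sup}

\begin{document}

\title[Blow-up of the Boltzmann Equation with Specular Reflections]{Finite Time Blow-up of the Hard Sphere Boltzmann Equation in a Rough Domain with Specular Reflections}
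\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a bounded connected open set of $\R^3$, whose boundary is $C^\infty$ away from one segment, in which the hard sphere Boltzmann equation with specular reflections blows up in finite time. The problem is locally well-posed in $L^\infty_{x,v}$ with a polynomial weight, and blow-up occurs for an open and dense set of continuous initial data. This set contains smooth local Maxwellians arbitrarily close to the global equilibrium. We deduce that in smooth domains there is no pointwise \textit{a priori} bound independent of the shape of the wall, even near equilibrium and with a positive accommodation coefficient. The mechanism is kinetic and involves no fluid singularity.
\end{abstract}

\maketitle

\textbf{Keywords:} Boltzmann equation; Hard spheres; Finite time blow-up; Specular reflection boundary conditions; Maxwell boundary conditions; Billiards.

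\tableofcontents

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}\label{sec:intro}

A dilute gas of hard spheres enclosed in a bounded open set $\Omega$ of $\R^3$ is described by a nonnegative density $F(t,x,v)$ of particles at position $x$ with velocity $v$. It evolves according to the Boltzmann equation
\begin{equation}\label{BE}
\partial_tF+v\cdot\nabla_xF=Q(F,F),\qquad F(0,x,v)=F_0(x,v).
\end{equation}
At a smooth point $x$ of the wall, with outward normal $n(x)$, we write $\mathcal R_xv=v-2(v\cdot n(x))n(x)$. Our main concern is the specular reflection law
\begin{equation}\label{SR}
F(t,x,v)=F(t,x,\mathcal R_xv)\qquad\text{for }v\cdot n(x)<0.
\end{equation}
It is the case $\alpha=0$ of the Maxwell boundary condition
\begin{equation}\label{MBC}
F(t,x,v)=(1-\alpha(x))F(t,x,\mathcal R_xv)+\alpha(x)\sqrt{2\pi}\,\mu(v)\int_{u\cdot n(x)>0}F(t,x,u)\,u\cdot n(x)\,du,
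\end{equation}
in which $\alpha(x)\in[0,1]$ is the accommodation coefficient and $\mu(v)=(2\pi)^{-3/2}e^{-\abs v^2/2}$.

\bigskip
The collision operator is $Q(F,F)=Q^+(F,F)-\nu(F)F$, with
$$Q^+(G,H)(v)=\int_{\R^3\times\S^2}\abs{v-v_*}G(v')H(v'_*)\,dv_*d\sigma,\qquad \nu(G)(v)=\int_{\R^3}\abs{v-u}G(u)\,du$$
and
$$v'=\frac{v+v_*}2+\frac{\abs{v-v_*}}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{\abs{v-v_*}}2\sigma.$$
The sphere always carries its uniform probability measure. Note that $Q^+$ is symmetric.

\bigskip
Under \eqref{SR} the gas is isolated: mass and energy are conserved and the $H$-theorem holds, whatever the shape of the vessel. Two basic questions are whether a bounded solution stays bounded, and whether this is at least true when $F_0$ is close to $\mu$. All the positive answers to the second question that we know of restrict the geometry of $\Omega$, and one may wonder whether such restrictions are only technical. We show that they cannot all be removed. There is a vessel in which both questions have a negative answer, and in which finite time blow-up is the generic behaviour.

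\subsection{Notations and assumptions}\label{subsec:notations}

\textbf{Function spaces.} We set $\jap v=(1+\abs v^2)^{1/2}$ and fix, for the whole article,
$$k>10\qquad\text{and}\qquad l=k-2.$$
We write $\norm f_j$ for the supremum of $\jap v^j\abs f$ over all the variables of $f$ except time. For solutions of \eqref{BE} it is an essential supremum. For a function of $v$ alone,
$$\norm f_{L^1_j}=\int\jap v^j\abs f\,dv,\qquad m_j(f)=\int\abs v^jf\,dv.$$
A function of $\abs v$ is called radial. The density and the temperature of a radial $f\geq0$ of positive mass are $\rho[f]=m_0(f)$ and $\theta[f]=m_2(f)/(3m_0(f))$. The radial Maxwellian with parameters $(\rho,\theta)$ is $M_{\rho,\theta}(v)=\rho\theta^{-3/2}\mu(v/\sqrt\theta)$. The letters $C$ and $c$ denote positive constants that may change from line to line.

\bigskip
\textbf{Domains and characteristics.} Every domain in which we solve \eqref{BE} is bounded, and its boundary has finite area and is $C^\infty$ outside at most one segment. Almost every line misses this segment and, by Sard's theorem, is nowhere tangent to the boundary. The billiard map is thus defined almost everywhere, and it preserves the finite measure $\abs{\omega\cdot n(x)}dS(x)d\omega$. By Poincar\'e's recurrence theorem almost every orbit has infinite length. Hence the billiard flow is defined for all times almost everywhere, and it preserves $dxdv$ (see \cite[Chapter 6]{CFS}).

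\bigskip
\textbf{Solutions.} A solution on $[0,T]$ is a function $F\geq0$ with $\sup_{[0,T]}\norm{F(t)}_k<\infty$ which is absolutely continuous along almost every free flight, with derivative $Q(F,F)$, and whose traces satisfy the initial and boundary conditions almost everywhere.

\subsection{Comparison with previous studies}\label{subsec:previous}

For specular reflections, the asymptotic stability of $\mu$ in a weighted $L^\infty_{x,v}$ space was proved by Guo \cite{Guo} in strictly convex analytic domains and by Kim and Lee \cite{KL1} in strictly convex $C^3$ domains. Some non-convex cylindrical and toroidal domains are treated in \cite{KL2,KKL}. Briant and Guo \cite{BG} obtained stability in every $C^1$ domain, with polynomial weights, for the Maxwell condition with $\alpha>\sqrt{2/3}$. Further results on Maxwell conditions can be found in \cite{Med}, and the linear $L^2$ theory is known for every accommodation coefficient \cite{BCMT}. The introduction of \cite{KKL} discusses how the billiard dynamics of a general domain might prevent one from passing from $L^2$ to $L^\infty$.

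Far from equilibrium, global renormalized solutions exist \cite{DL}, but the pointwise theory in three dimensions is conditional (see \cite{HJKLP} and the references therein). Blow-up has long been known when the loss term is deleted \cite{ACI}. It was recently obtained for \emph{very hard} potentials, beyond hard spheres, for the Landau equation \cite{BCGJVY} and for the cutoff Boltzmann equation \cite{JSWZZ}. Both proofs start from an imploding solution of the compressible Euler equations, and obstructions to this approach for physical kernels are described in \cite{GHS}. For hard spheres we mention the ill-posedness and instability results \cite{CGSZ,CSZ} in Sobolev spaces of low regularity, and the non-uniqueness of renormalized solutions in \cite{OAI}.

\bigskip
We are not aware of an earlier example of finite time blow-up from bounded data for the full hard sphere equation in dimension three. Our example depends on a singularity of the boundary, as does the blow-up of Elgindi and Jeong \cite{EJ} for the Euler equations in a domain with a corner. It leaves the regularity problem open on the torus and in a fixed smooth domain.

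Several of our tools are classical. The absorption of the gain term by the loss term with a polynomial weight goes back to Carleman \cite{Car} and is central in \cite{GMM,BG}. The trend to equilibrium for the homogeneous equation is taken from Lu and Mouhot \cite{LM}. Conical mirrors are standard light concentrators \cite{Wil}, and skimming the axial part of a gas jet is how molecular beams are produced \cite{KG}. The idea of realising prescribed scattering laws with small mirrors is developed, without collisions, in \cite{Pla,ABS}. The new points are that a chain of such elements makes the Boltzmann equation reproduce a \emph{non-conservative} homogeneous equation, and that the latter blows up from data arbitrarily close to equilibrium.

\subsection{Organisation of the article}\label{subsec:organisation}

Section \ref{sec:main} states the results and explains the strategy, which rests on a reduced kinetic system. Section \ref{sec:local} gives a local Cauchy theory for \eqref{BE} and for this system. In Section \ref{sec:reduced} we prove that the reduced system blows up. Section \ref{sec:obstacles} is purely geometric and builds the obstacles. Section \ref{sec:comparison} shows that bounded solutions of \eqref{BE} follow the reduced system near these obstacles. The main theorems are proved in Section \ref{sec:conclusion}.

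%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Main results}\label{sec:main}

We call \emph{obstacle} a closed ball or a compact solid torus with $C^\infty$ boundary. Our vessel is an arbitrary smooth container from which a sequence of small obstacles has been removed.

\begin{theorem}\label{theo:main}
Let $\Omega_0$ be a bounded $C^\infty$ domain of $\R^3$, let $\Sigma\subset\Omega_0$ be a closed segment of positive length and let $\eps_0>0$. There are pairwise disjoint sets $\cK_1,\cK_2,\dots$ in $\Omega_0\setminus\Sigma$, each a finite disjoint union of obstacles, which accumulate only on $\Sigma$, lie within distance $\eps_0$ of it and have total surface area at most $\eps_0$, such that the following holds in the connected open set
$$\Omega=\Omega_0\setminus\Big(\Sigma\cup\bigcup_{n\geq1}\cK_n\Big).$$
Let $k>10$. Let $\mathcal X_k$ be the set of continuous $F_0\geq0$ on $\overline\Omega\times\R^3$ that satisfy \eqref{SR} on $\partial\Omega\setminus\Sigma$ and $\norm{F_0}_k<\infty$, with the topology of this norm.
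\begin{enumerate}
\item For every $F_0$ in $\mathcal X_k$, the problem \eqref{BE}--\eqref{SR} has a unique maximal solution, defined on an interval $[0,T^*)$. If $T^*<\infty$ then
\begin{equation}\label{blowup}
\int_0^{T^*}\Big(\esssup_{x\in\Omega}\int_{\R^3}\jap vF(t,x,v)\,dv\Big)dt=+\infty.
\end{equation}
\item If $F_0=\rho_0(x)\mu(v)$, where $\rho_0$ is continuous and positive on $\overline{\Omega}_0$ and is not constant on $\Sigma$, then $T^*<\infty$.
\item There is an open and dense subset of $\mathcal X_k$, containing the data of $(2)$, on which $T^*<\infty$.
\end{enumerate}
\end{theorem}

Point $(2)$ applies in particular to small smooth perturbations of the equilibrium.

\begin{cor}\label{cor:small}
Let $\zeta\in C_c^\infty(\Omega_0)$ be non-constant on $\Sigma$, with $\abs\zeta\leq1$ and $\int_\Omega\zeta\,dx=0$. For every $\delta$ in $(0,1)$, the datum $(1+\delta\zeta(x))\mu(v)$ has the same mass, momentum and energy as $\mu$, and its solution in $\Omega$ blows up in finite time.
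\end{cor}

\begin{remark}
Let us comment on these statements.
\begin{enumerate}
\item By \eqref{blowup}, the sum of the mass and energy densities is unbounded. The singularity is therefore macroscopic and is not an artefact of the weight.
\item The set $\Omega$ depends neither on $k$ nor on the datum. It is not Lipschitz near $\Sigma$, so there is no conflict with the stability theorems quoted above.
\item The proof bounds $T^*$ from above. It does not locate the first singularity and does not describe its profile.
\end{enumerate}
\end{remark}

The same construction says something about Maxwell conditions and about smooth domains.

\begin{theorem}\label{theo:maxwell}
In Theorem \ref{theo:main} there is moreover a non-increasing sequence $\alpha_n>0$ with the following property. For every $F_0$ as in point $(2)$ there exists $T<\infty$ such that:
\begin{enumerate}
\item if $\alpha:\partial\Omega\to[0,1]$ is measurable and $\alpha\leq\alpha_n$ on $\partial\cK_n$ for all $n$, then \eqref{BE} with the boundary condition \eqref{MBC} has no solution in $\Omega$ on $[0,T]$;
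\item for every $K>0$, if $n$ is large enough and $\alpha\in[0,\alpha_n]$ is constant, then \eqref{BE} with \eqref{MBC} has no solution satisfying $\sup_{[0,T]}\norm{F(t)}_k\leq K$ in the $C^\infty$ domain $\Omega_n=\Omega_0\setminus(\cK_1\cup\dots\cup\cK_n)$.
\end{enumerate}
\end{theorem}

\begin{remark}
In point $(1)$ the outer wall may be purely diffusive and $\alpha$ may be positive everywhere. Point $(2)$ shows that in smooth domains no pointwise estimate can depend only on the datum, the time, and bounds on the diameter, volume and area of the vessel. This remains so for data arbitrarily close to $\mu$.
\end{remark}

\subsection{Description of the strategy}\label{subsec:strategy}

For two radial functions $g$ and $a$, define
\begin{equation}\label{defA}
f_v(u)=g(u)\one_{\{u\cdot v>0\}}+a(u)\one_{\{u\cdot v\leq0\}},\qquad \cA(g,a)(v)=Q^+(f_v,f_v)(v)-\nu(f_v)(v)\,g(v).
\end{equation}
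Thus $\cA(g,a)(v)$ is the collision term felt by a particle of velocity $v$ when the gas moving with it is distributed as $g$ and the gas moving against it is distributed as $a$. It is again a radial function. Since $f_v$ depends on $v$, the operator $\cA$ conserves neither mass nor energy.

Given $d>0$ and $\eta\in(0,1)$, the \emph{reduced system} for radial unknowns $a(t,s,v)$, $s\leq d$, and $g(t,v)$ is
\begin{align}
\partial_ta+\abs v\partial_sa&=Q(a,a),\label{eqa}\\
\partial_tg&=(1-\eta)Q(g,g)+\eta\,\cA\big(g,a(t,d,\cdot)\big).\label{eqg}
\end{align}
We shall use it with two points $q\neq p$ of $\Sigma$, with $d=\abs{p-q}$, and with the data
\begin{equation}\label{data}
a(0,s,v)=F_0(\Gamma(s),v),\qquad g(0,v)=F_0(p,v),\qquad \Gamma(s)=q+\max\{s,0\}\frac{p-q}d.
\end{equation}
The proof has four steps.

\bigskip
\textbf{Step 1: Local theory.} With a large polynomial weight, the gain term is at most $2/3$ of the loss term, up to harmless contributions. This gives existence, stability and a continuation criterion, with constants that do not see the geometry.

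\bigskip
\textbf{Step 2: Blow-up of the reduced system.} Equation \eqref{eqa} carries the gas from $q$ to $p$, and $a(t,d,\cdot)$ tends to the Maxwellian with the density and temperature found at $q$. For small $\eta$, the solution of \eqref{eqg} stays close to a Maxwellian whose parameters move slowly. An explicit computation shows that if the gas is denser and at least as hot at $p$ as at $q$, then the density of $g$ obeys a Riccati inequality.

\bigskip
\textbf{Step 3: Chains of pipes.} We place short pipes, each with a conical mouth, along a long polygonal line. Each pipe is much thinner than the one before. It collects only the nearly axial particles leaving its predecessor, and its mouth spreads them over all forward directions. If the far end of a pipe is closed except for a pinhole, the axial particles travel through an isotropic gas and feel $Q$. If the far end is open, the surrounding gas enters backwards and they feel $\cA$. A first chain, made of closed pipes, realises \eqref{eqa}. A second chain, placed inside the last pipe of the first one and with a proportion $\eta$ of open pipes, realises \eqref{eqg}. The conservation laws and the $H$-theorem are no obstruction, because the amplified gas fills a smaller and smaller volume.

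\bigskip
\textbf{Step 4: Comparison.} The domain contains finer and finer copies of this device. If $F$ were bounded up to the blow-up time of $g$, a Gr\"onwall argument would show that $F$ converges to $g$ inside these copies. Then $g$ would be bounded too.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Local Cauchy theory with polynomial weights}\label{sec:local}

In this section we prove the following result, where $\mathfrak m(t)=\sup_x\norm{F(t,x,\cdot)}_{L^1_1}$.

\begin{theorem}\label{theo:local}
Let $F_0\geq0$ with $\norm{F_0}_k<\infty$. Then \eqref{BE}--\eqref{SR} has a unique maximal solution, defined on some $[0,T^*)$. It satisfies
\begin{equation}\label{apriori}
\norm{F(t)}_k\leq3\norm{F_0}_k\exp\Big(C\int_0^t\mathfrak m(\tau)\,d\tau\Big),
\end{equation}
and $\int_0^{T^*}\mathfrak m=+\infty$ if $T^*<\infty$. Two solutions bounded by $K$ in the norm $\norm\cdot_k$ satisfy
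\begin{equation}\label{stability}
\|F(t)-\tilde F(t)\|_l\leq3e^{CKt}\|F_0-\tilde F_0\|_l.
\end{equation}
The same statements hold, among nonnegative radial Borel functions, for the homogeneous equation, for \eqref{eqa}, and for the system \eqref{eqa}--\eqref{eqg}. The supremum in $x$ is then replaced by the supremum in $s$ and over the unknowns.
\end{theorem}

\subsection{Pointwise estimates on the collision operator}

\begin{lemma}\label{lem:Q}
Let $j>8$ and $G\geq0$. For all $v$,
\begin{align}
\jap v^jQ^+(G,G)(v)&\leq\norm G_j\Big(\frac23\nu(G)(v)+C\norm G_{L^1_1}\Big),\label{Q1}\\
\jap v^j\abs{Q^+(G,H)(v)}&\leq\norm H_j\Big(\frac13\nu(G)(v)+C\norm G_{j+2}\Big).\label{Q2}
\end{align}
Moreover, for $\abs v\leq R$,
\begin{equation}\label{Q3}
\abs{Q^+(G,H)(v)}+\norm G_j\abs{\nu(H)(v)}\leq C_R\norm G_j\norm H_j^{1/2}\norm H_{L^1}^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:Q}]
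Let $\Pi$ be the plane through $v$ orthogonal to $u-v$. Carleman's representation \cite{Car} reads, with our normalisation,
\begin{equation}\label{carleman}
Q^+(G,H)(v)=\frac1\pi\int_{\R^3}\frac{G(u)}{\abs{u-v}}\int_\Pi H(z)\,dz\,du.
\end{equation}
The underlying measure on the pairs $(u,z)=(v',v'_*)$ is symmetric. If $\Pi$ is at distance $D$ from the origin, then
\begin{equation}\label{plane}
\int_\Pi\jap z^{-j}dz=\frac{2\pi}{j-2}\jap D^{2-j}.
\end{equation}
So the left-hand side of \eqref{Q3} is at most $C\norm G_j\int\abs{H(u)}(\abs{u-v}^{-1}+\abs{u-v})du$, and the Cauchy--Schwarz inequality gives \eqref{Q3}.

If $\abs u\leq\delta\abs v$ then $D\geq\sqrt{1-\delta^2}\abs v$ and $\abs{u-v}\geq(1-\delta)\abs v$. By \eqref{plane}, these $u$ contribute to $\jap v^j\abs{Q^+(G,H)}$ at most
$$\frac2{j-2}\,\frac{(1-\delta^2)^{1-j/2}}{(1-\delta)^2}\,\frac{\jap v^2}{\abs v^2}\,\norm H_j\nu(G)(v).$$
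As $2/(j-2)<1/3$, we can fix $\delta$ and $R_0$ such that this is at most $\frac13\norm H_j\nu(G)$ for $\abs v\geq R_0$. For such $v$, the remaining $u$ contribute at most
$$C\norm H_j\norm G_{j+2}\jap v^j\int_{\abs u>\delta\abs v}\frac{du}{\abs u^{j+2}\abs{u-v}}\leq C\norm H_j\norm G_{j+2}.$$
Together with \eqref{Q3} for $\abs v\leq R_0$, this proves \eqref{Q2}.

We turn to \eqref{Q1} for $\abs v\geq R_0$. The regions $\abs u\leq\delta\abs v$ and $\abs z\leq\delta\abs v$ each contribute at most $\frac13\norm G_j\nu(G)$. In the remaining region we may assume $\abs{z-v}\leq\abs{u-v}$, at the cost of a factor $2$. Then $z$ lies in a disc of area $\pi\abs{u-v}^2$, and the contribution is at most
$$2\,\frac{\jap v^j}{\jap{\delta v}^j}\norm G_j\int_{\abs u>\delta\abs v}\abs{u-v}G(u)\,du\leq C\norm G_j\norm G_{L^1_1}.$$
For $\abs v\leq R_0$ the same disc argument gives $Q^+(G,G)\leq2\norm G_0\nu(G)\leq C\norm G_j\norm G_{L^1_1}$.
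\end{proof}

Let $G,\tilde G\geq0$ and put $\bar\nu=\frac12\nu(G+\tilde G)$. We shall write differences in the form
\begin{equation}\label{difference}
\begin{split}
Q(G,G)-Q(\tilde G,\tilde G)&=-\bar\nu\,(G-\tilde G)+\cS(G-\tilde G),\\
\cS(H)&=Q^+(G+\tilde G,H)-\tfrac12(G+\tilde G)\nu(H).
\end{split}
\end{equation}
Since $k=l+2$, inequality \eqref{Q2} yields
\begin{equation}\label{boundS}
\jap v^l\abs{\cS(H)}\leq\Big(\frac23\bar\nu+C\|G+\tilde G\|_k\Big)\norm H_l.
\end{equation}
These bounds are used through the following consequence of Duhamel's formula. If $\bar\nu,\beta\geq0$ and $N\geq 0$ is non-decreasing, then
\begin{equation}\label{absorb}
\abs{y'+\bar\nu y}\leq\Big(\frac23\bar\nu+\beta\Big)N\quad\Longrightarrow\quad\abs{y(t)}\leq\abs{y(0)}+\frac23N(t)+\int_0^t\beta N\,d\tau.
\end{equation}

\subsection{Proof of Theorem \ref{theo:local}}

The speed is constant along a billiard trajectory. We apply \eqref{Q1} and \eqref{absorb} to $y=\jap v^kF$, with $N(t)=\sup_{[0,t]}\norm F_k$, and obtain
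\begin{equation}\label{gronwall}
N(t)\leq3\norm{F_0}_k+C\int_0^t\mathfrak mN\,d\tau.
\end{equation}
This gives \eqref{apriori}. In the same way \eqref{difference}, \eqref{boundS} and \eqref{absorb} give \eqref{stability}, and hence uniqueness.

For existence, multiply $F_0$ and $Q$ by $\one_{\{\abs v\leq n\}}$. The truncated problem is solved for a short time by a contraction argument on the exponential Duhamel form, which preserves nonnegativity. Its solution $F_n$ satisfies \eqref{gronwall}. Since $\mathfrak m\leq CN$, it exists and is bounded by $6\norm{F_0}_k$ up to a time $c/\norm{F_0}_k$. For $n'>n$ we have $\jap v^l\abs{F_{n'}-F_n}\leq Cn^{-2}$ on $\{\abs v>n\}$, and the proof of \eqref{stability} applies on $\{\abs v\leq n\}$. Thus $\norm{F_{n'}-F_n}_l\leq Cn^{-2}$, and the limit is a solution by \eqref{Q3}. The lower bound on the lifespan and \eqref{apriori} imply the continuation criterion.

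Nothing changes for the homogeneous equation or for \eqref{eqa}, whose backward characteristics stay in $\{s\leq d\}$. In \eqref{eqg}, the gain term and the collision frequency are the same convex combination of those of $g$ and those of $f_v$. Moreover, $f_v$ depends linearly on $(g,a)$ and
$$\norm{f_v}_j\leq\max\{\norm g_j,\norm a_j\},\qquad\norm{f_v}_{L^1_1}\leq\norm g_{L^1_1}+\norm a_{L^1_1}.$$
All the estimates above therefore hold for the pair $(a,g)$. \qed

\begin{cor}\label{cor:continuity}
Let $(a,g)$ solve the reduced system on $[0,T]$. If $s\mapsto a(0,s,\cdot)$ is uniformly continuous for the norm $\norm\cdot_l$, then so are $(t,s)\mapsto a(t,s,\cdot)$ and $t\mapsto g(t,\cdot)$. The statement on $a$ only uses \eqref{eqa}.
\end{cor}

\begin{proof}[Proof of Corollary \ref{cor:continuity}]
For $h>0$ the function $a(t,s-h,v)$ solves \eqref{eqa}, so \eqref{stability} gives the continuity in $s$. By \eqref{Q1}, the derivatives of $a$ and $g$ along characteristics are $O(\jap v^{1-k})$. This gives the continuity in $t$ on bounded sets of velocities. Large velocities are negligible because $l<k$.
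\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Blow-up for the reduced system}\label{sec:reduced}

All the initial data in this section are radial and nonnegative, with finite norm $\norm\cdot_k$. The datum $a_0$ is always continuous in $s$ for $\norm\cdot_l$, and independent of $s$ for $s\leq0$. Our goal is the following theorem.

\begin{theorem}\label{theo:reduced}
There is an open set $\mathcal O\subset(0,\infty)^2$ containing $(1,\infty)\times[1,\infty)$ with the following property. For every $b_0(v)$ of positive mass and every $K>0$ there exists $\delta_0>0$ such that, if
\begin{equation}\label{conda}
d<\delta_0,\qquad\norm{a_0}_k<K,\qquad\norm{a_0-b_0}_l<\delta_0
\end{equation}
and
\begin{equation}\label{condg}
\Big(\frac{\rho[g_0]}{\rho[a_0(0,\cdot)]},\frac{\theta[g_0]}{\theta[a_0(0,\cdot)]}\Big)\in\mathcal O,
\end{equation}
then for all sufficiently small $\eta>0$ the solution of \eqref{eqa}--\eqref{eqg} with data $(a_0,g_0)$ has a finite lifespan $T_b$, and $\int_0^{T_b}\norm{g(t)}_{L^1_1}dt=+\infty$.
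\end{theorem}

\subsection{Preliminaries: the homogeneous equation}

Both $Q$ and $\cA$ are compatible with the scaling
\begin{equation}\label{scaling}
g(t,v)\longmapsto\rho^{-1}\theta^{3/2}\,g\Big(\frac t{\rho\sqrt\theta},\sqrt\theta\,v\Big).
\end{equation}
We use the hard sphere case of the relaxation theorem of Lu and Mouhot \cite{LM}. It states that there are absolute constants $C,c>0$ such that every nonnegative conservative solution of $\partial_tb=Q(b,b)$ with the mass, momentum and energy of $\mu$ satisfies
\begin{equation}\label{LM}
\forall t\geq0,\qquad\norm{b(t)-\mu}_{L^1_2}\leq Ce^{-ct}.
\end{equation}
Other densities and temperatures are reached by \eqref{scaling}. The next lemma is essentially due to Carleman \cite{Car}, and we include a short proof.

\begin{lemma}\label{lem:homogeneous}
Let $b_0$ have positive mass and let $M$ be the Maxwellian with the same density and temperature. The homogeneous solution $b$ is global, bounded for $\norm\cdot_k$, and $\norm{b(t)-M}_l\to0$.
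\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:homogeneous}]
Mass and energy are conserved, so $b$ is global. By \eqref{LM}, $m_1(b(t))$ is bounded from below. The function $\nu(b)$ is convex and radial, whence $\nu(b)\geq\max\{m_1,m_0\abs v\}\geq c\jap v$.

By Newton's theorem, the average of $\abs{v'}^{-1}$ over $\sigma$ is at most $2/\abs{v-v_*}$. Thus $m_{-1}'\leq2m_0^2-cm_{-1}$ and $m_{-1}$ is bounded. For radial $b$ we have $\int b(u)\abs{u-v}^{-1}du\leq m_{-1}$ and $\int_\Pi b\leq m_{-1}/2$, so $Q^+(b,b)$ is bounded by \eqref{carleman}. Using \eqref{Q1} for large $v$, we get $\jap v^kQ^+(b,b)\leq\nu(b)(\frac34\norm b_k+C)$ for all $v$. Duhamel's formula then bounds $\norm b_k$ uniformly in time.

Finally, $h=b-M$ solves $\partial_th+\nu(b)h=Q^+(b+M,h)-M\nu(h)$. By \eqref{Q3} and \eqref{LM}, the right-hand side tends to $0$ locally uniformly in $v$, and so does $h$. We conclude since $l<k$.
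\end{proof}

\subsection{Relaxation of the first equation}

\begin{prop}\label{prop:relay}
Given $b_0$ and $K$ as in Theorem \ref{theo:reduced}, there is $\delta_0>0$ such that, under \eqref{conda}, the solution of \eqref{eqa} is global and $\norm{a(t)-M}_l\to0$. Here $M$ is the Maxwellian with the density and temperature of $a_0(0,\cdot)$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:relay}]
For small $\delta_0$ the parameters of $M$ are close to those of $b_0$, and the constants below depend only on $b_0$. Put $h=a-M$, $N(t)=\norm{h(t)}_l$ and $N_1(t)=\sup_s\norm{h(t,s,\cdot)}_{L^1}$. The function $N$ is continuous by Corollary \ref{cor:continuity}. We have
$$\big(\partial_t+\abs v\partial_s+\nu(M)\big)h=S,\qquad S=2Q^+(M,h)-M\nu(h)+Q(h,h).$$
We bound the linear part of $S$ by \eqref{Q2} for large $v$ and by \eqref{Q3} for bounded $v$. We bound the quadratic part by \eqref{Q1} applied to $\abs h$. Since $\nu(M)\geq c\jap v$, this gives
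\begin{equation}\label{relayS}
\jap v^l\abs S\leq\nu(M)\Big(\frac34N+CN_1+CN^2\Big).
\end{equation}

By uniqueness, $a$ does not depend on $s$ for $s\leq0$ and solves the homogeneous equation there. Hence $\norm{h(t,0,\cdot)}_{L^1}\leq Ce^{-ct}$. Suppose that $N\leq1$ on $[t_0,t]$. The derivative of $h$ along a characteristic is then at most $C\jap v^{1-l}N$. Follow the characteristics through $(t,s)$ and $(t,0)$ backwards during the time $\tau=\min\{d/\abs v,t-t_0\}$. Either both end in $\{s\leq0\}$, where the two values of $h$ agree, or they reach the time $t_0$. Integrating in $v$, we find
\begin{equation}\label{relayN1}
N_1(t)\leq Ce^{-ct}+2N(t_0)\int_{\abs v(t-t_0)<d}\frac{dv}{\jap v^l}+Cd\int_{\R^3}\Big(\sup_{[t-\tau,t]}N\Big)\frac{dv}{\abs v\jap v^{l-1}}.
\end{equation}
By Duhamel's formula, $\bar N(t)=\sup_{[t_0,t]}N$ therefore satisfies, for some $C_1\geq1$,
$$\bar N\leq C_1\big(N(t_0)+e^{-ct_0}\big)+\Big(\frac34+C_1d+C_1\bar N\Big)\bar N.$$
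Let $\delta_1=1/(16C_1)$ and $d\leq\delta_1$. Assume that $a$ exists up to a time $t_0$ such that
\begin{equation}\label{smallt0}
N(t_0)+e^{-ct_0}\leq\delta_1^2.
\end{equation}
A continuity argument gives $\bar N\leq\delta_1/2$, so that $a$ is global. Let $N^*=\limsup_{t\to\infty}N$. Fatou's lemma in \eqref{relayN1} yields $\limsup N_1\leq CdN^*$. Then \eqref{relayS} gives $N^*\leq\frac78N^*$, that is $N^*=0$.

It remains to obtain \eqref{smallt0}. Let $b$ be the homogeneous solution starting from $b_0$, and let $M_b$ be its limit. By Lemma \ref{lem:homogeneous} we can fix $t_0$ such that $\norm{b(t_0)-M_b}_l+e^{-ct_0}\leq\delta_1^2/2$. On $[0,t_0]$, as long as $\norm{a-b}_l\leq1$, estimate \eqref{apriori} bounds $\norm a_k$, and \eqref{stability} gives $\norm{a-b}_l\leq C(K,t_0)\delta_0$. For small $\delta_0$ this bound thus holds on all of $[0,t_0]$. Since also $\norm{M-M_b}_l\leq C\delta_0$, we get \eqref{smallt0}.
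\end{proof}

\subsection{Action of $\cA$ on Maxwellians}

Let $I_j(g,a)=\int\cA(g,a)\abs v^jdv$. Exchanging pre- and post-collisional velocities in the gain term gives
\begin{equation}\label{weak}
I_j(g,a)=\int\abs{v-v_*}\Big[\abs{v'}^jf_{v'}(v)f_{v'}(v_*)-\abs v^jg(v)f_v(v_*)\Big]dvdv_*d\sigma.
\end{equation}
In particular, $I_0$ and $I_2$ are bounded quadratic forms in $(g,a)\in L^1_3\times L^1_3$. The next lemma is the source of the blow-up.

\begin{lemma}\label{lem:sign}
There is $c_0>0$ such that, for all $\rho\geq1$ and $\theta\geq1$,
\begin{align}
I_0(M_{\rho,\theta},\mu)&\geq c_0\,\rho(\rho-1)\sqrt\theta,\label{sign0}\\
I_2(\rho\mu,\mu)&\geq\tfrac72\,I_0(\rho\mu,\mu).\label{sign2}
\end{align}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:sign}]
We write
$$r=\abs v,\quad r_*=\abs{v_*},\quad\xi=\frac{v\cdot v_*}{rr_*},\quad w=\abs{v-v_*},\quad V=\frac{v+v_*}2.$$
Against a product of radial functions, $\xi$ is uniformly distributed on $[-1,1]$. We put $m=m_1(\mu)=\sqrt{8/\pi}$ and recall that $m_2(\mu)=3$ and $m_3(\mu)=4m$. Consider the events
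$$B=\{v'\cdot v<0\},\qquad B_*=\{v'\cdot v_*<0\}.$$
As $\sigma$ varies, $v'\cdot v_*/r_*$ is uniform on an interval of centre $(r_*+r\xi)/2$ and length $w$. Since $w\geq-(r_*+r\xi)$, we deduce
\begin{equation}\label{cap}
2w\int\one_{B_*}d\sigma=(w-r_*-r\xi)_+.
\end{equation}
For $\xi<0$ we have $w\geq r_*-r\xi$, and the positive part can be dropped.

Let $g=M_{\rho,\theta}$ and $h=g-\mu$. Then $f_v(u)=g(u)-h(u)\one_{\{u\cdot v\leq0\}}$ and $Q(g,g)=0$, so \eqref{weak} becomes
\begin{equation}\label{expand}
\begin{split}
I_j(g,\mu)={}&\int w\Big[r^j\one_{\{\xi<0\}}-2\abs{v'}^j\one_{B_*}\Big]g(v)h(v_*)\,dvdv_*d\sigma\\
&+\int w\abs{v'}^j\one_{B\cap B_*}h(v)h(v_*)\,dvdv_*d\sigma.
\end{split}
\end{equation}

\bigskip
\textbf{Step 1: The mass.} Take $j=0$ and average in $(\xi,\sigma)$. By \eqref{cap}, the kernel of the first integral is
$$\Phi_1(r,r_*)=\frac{r_*}2-\frac r4-\frac12\int_0^1(w-r_*-r\xi)_+\,d\xi.$$
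Since $\partial w/\partial r_*\leq1$, the function $\Phi_1-r_*/2$ is non-decreasing in $r_*$. Since $w<r+r_*$ for $\xi\geq0$ and $r,r_*>0$, we also have $\Phi_1>(r_*-r)/2$. Hence
$$c_0=\int\Phi_1(r,r_*)\,\mu(v)\mu(v_*)\,dvdv_*>0.$$
We split $h=(\rho-1)M_{1,\theta}+(M_{1,\theta}-\mu)$. We use the homogeneity of $\Phi_1$ for the first part, and $\Phi_1(r,\sqrt\theta r_*)-\Phi_1(r,r_*)\geq(\sqrt\theta-1)r_*/2$ for the second. The first integral of \eqref{expand} is thus at least
\begin{equation}\label{linearpart}
c_0\,\rho(\rho-1)\sqrt\theta+\tfrac12\,\rho\,m(\sqrt\theta-1).
\end{equation}

On $B\cap B_*$ we have $v'\cdot V<0$. Moreover $w^2-4\abs V^2=-4rr_*\xi$ and $w+2\abs V\geq2\max\{r,r_*\}$. The kernel $\Phi_2$ of the second integral therefore satisfies
$$0\leq\Phi_2(r,r_*)\leq\frac12\int_{-1}^1\frac{(w-2\abs V)_+}2\,d\xi\leq\frac14\min\{r,r_*\}.$$
As $h_+\leq g$ and $h_-\leq(\mu-M_{1,\theta})_+$, the second integral is at least $-\frac12\rho\,m_1\big((\mu-M_{1,\theta})_+\big)$. From $\partial_\vartheta M_{1,\vartheta^2}=\vartheta^{-1}(\abs v^2/\vartheta^2-3)M_{1,\vartheta^2}$ we infer
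$$m_1\big((\mu-M_{1,\theta})_+\big)\leq(\sqrt\theta-1)\int\abs v(3-\abs v^2)_+\,\mu\,dv=(\sqrt\theta-1)\,m\int_0^3(3-y)\frac{ye^{-y/2}}4\,dy.$$
The last integral equals $7e^{-3/2}-1<1$. The negative contribution is thus absorbed by the second term of \eqref{linearpart}, and \eqref{sign0} follows.

\bigskip
\textbf{Step 2: The energy.} Now $g=\rho\mu$ and $h=(\rho-1)\mu$. Write
$$\E[Y]=\int wY\mu(v)\mu(v_*)\,dvdv_*d\sigma,\qquad e=\frac{r^2+r_*^2}2.$$
If $Y$ is homogeneous of degree $0$ in $(v,v_*)$, polar coordinates in $\R^6$ give $\E[eY]=\frac72\E[Y]$. By symmetry, $\E[r^2\one_{\{\xi<0\}}]=\E[e\one_{\{\xi<0\}}]$. Hence \eqref{expand} gives
$$I_2-\tfrac72I_0=\rho(\rho-1)P_1-(\rho-1)^2P_2,$$
where
$$P_1=2\,\E\big[(e-\abs{v'}^2)\one_{B_*}\big],\qquad P_2=\E\big[(e-\abs{v'}^2)\one_{B\cap B_*}\big].$$
It suffices to prove that $P_1\geq3m/8\geq P_2$.

Let $\sigma_0=(v-v_*)/w$. For fixed $V$ and $w$, the map $(\sigma_0,\sigma)\mapsto(-\sigma,-\sigma_0)$ exchanges $v_*$ and $v'$ and preserves $\E$, $e$ and $B_*$. We may therefore replace $\abs{v'}^2$ by $r_*^2$ in $P_1$. Using \eqref{cap} and symmetrising in $(v,v_*)$,
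$$P_1=\frac14\int(r^2-r_*^2)\Big[(w-r_*-r\xi)_+-(w-r-r_*\xi)_+\Big]\mu(v)\mu(v_*)\,dvdv_*.$$
The two arguments differ by $(r-r_*)(1-\xi)$, so the integrand is nonnegative. We keep only $\xi<0$ and get
$$P_1\geq\frac14\cdot\frac34\int(r^2-r_*^2)(r-r_*)\,\mu(v)\mu(v_*)\,dvdv_*=\frac3{16}(8m-6m)=\frac{3m}8.$$

For $P_2$, note that $e-\abs{v'}^2=-w\,V\cdot\sigma$. This is positive on the set $\{v'\cdot V<0\}=\{w\,V\cdot\sigma<-2\abs V^2\}$, which contains $B\cap B_*$. We compute
$$w\int(e-\abs{v'}^2)\one_{\{v'\cdot V<0\}}\,d\sigma=\frac14\abs V\big(w^2-4\abs V^2\big)_+=\abs Vrr_*\xi_-.$$
Against $\mu(v)\mu(v_*)$, the function $rr_*\xi_-$ has integral $m^2/4$. Since $4\abs V^2=r^2+r_*^2+2rr_*\xi$, the function $4\abs V^2rr_*\xi_-$ has integral $2m^2-3$. By the Cauchy--Schwarz inequality,
$$P_2\leq\frac m4\sqrt{2m^2-3}=\frac m4\sqrt{\frac{16}\pi-3}<\frac{3m}8,$$
because $\pi>64/21$.
\end{proof}

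\subsection{Proof of Theorem \ref{theo:reduced}}

\textbf{Step 1: The set $\mathcal O$.} Put $J=I_2/3-I_0$. By scaling, Lemma \ref{lem:sign} says that, for $\rho,\theta\geq1$,
$$I_0(\mu,M_{1/\rho,1/\theta})\geq c_0\Big(1-\frac1\rho\Big),\qquad J(\mu,M_{1/\rho,1})\geq\frac{c_0}6\Big(1-\frac1\rho\Big).$$
The values of $I_0$ and $J$ at $(\mu,M_{1/\rho,1/\theta})$ are continuous functions of $(1/\rho,\theta)$ on $[0,1]\times(0,\infty)$. Hence for each $\rho_1>1$ there are $\theta_1\in(1/2,1)$ and $c_1>0$ such that
\begin{equation}\label{margins}
\forall\rho\geq\rho_1,\ \forall\theta\geq\theta_1,\qquad I_0(\mu,M_{1/\rho,1/\theta})\geq2c_1,\qquad J(\mu,M_{1/\rho,1/\theta_1})\geq2c_1.
\end{equation}
We let $\mathcal O$ be the union, over $\rho_1>1$, of the quadrants $(\rho_1,\infty)\times(\theta_1,\infty)$.

Take $\delta_0$ from Proposition \ref{prop:relay}. After the scaling \eqref{scaling}, the function $A(t)=a(t,d,\cdot)$ is bounded and tends to $\mu$ for $\norm\cdot_l$. It does not depend on $\eta$. The density and temperature $(\rho,\theta)$ of $g(t)$ start inside one of the quadrants, and we work as long as they stay in its closure. The constants below do not depend on $\eta$.

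Let $\hat G(v)=\rho^{-1}\theta^{3/2}G(\sqrt\theta v)$ and $\tau(t)=\int_0^t\rho\sqrt\theta\geq t/2$. Since $Q$ conserves mass and energy,
\begin{equation}\label{slow}
\frac{d\log\rho}{d\tau}=\eta\,I_0(\hat g,\hat A),\qquad\frac{d\log\theta}{d\tau}=\eta\,J(\hat g,\hat A).
\end{equation}

\bigskip
\textbf{Step 2: Moments.} Put $n_j=m_j(\hat g)$, so that $n_0=1$ and $n_2=3$. As $l>8$, $\rho\geq1$ and $\theta\geq1/2$, we have $\|\hat A\|_{L^1_5}\leq C$. From $\abs{\cA(g,A)}\leq Q^+(g+A,g+A)+\nu(g+A)g$ we get
\begin{equation}\label{boundA}
\|\cA(\hat g,\hat A)\|_{L^1_j}\leq Cn_{j+1}\qquad\text{for }j=2,4.
\end{equation}
The average of $\abs{v'}^4+\abs{v'_*}^4$ over $\sigma$ is $2e^2+\frac23w^2\abs V^2\leq\frac83e^2$, in the notation of Lemma \ref{lem:sign}. With $\nu(\hat g)\geq\abs v$ this gives the Povzner inequality \cite{Pov}
$$\int Q(\hat g,\hat g)\abs v^4dv\leq4n_3-\frac13n_5.$$
By H\"older's inequality, $n_3n_4\leq n_2n_5$, $n_3\leq n_5^{3/5}$ and $n_4\leq n_5$. So for small $\eta$,
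$$\frac{dn_4}{d\tau}\leq(1-\eta)\Big(4n_3-\frac{n_5}3\Big)+C\eta(n_5+n_3n_4)\leq C-\frac{n_4}{12}.$$
Thus $n_4\leq C$, and both derivatives in \eqref{slow} are $O(\eta)$.

\bigskip
\textbf{Step 3: Closeness to a Maxwellian.} We claim that for every $\delta>0$ there is $\tau_1$ such that, for all small $\eta$,
\begin{equation}\label{close}
\tau(t)\geq\tau_1\quad\Longrightarrow\quad\norm{\hat g(t)-\mu}_{L^1_3}\leq\delta.
\end{equation}
Let $t'$ be such that $\tau(t)-\tau(t')=\tau_1$, and use \eqref{scaling} to have $\rho=\theta=1$ at time $t'$. By Step 2, $\rho$ and $\theta$ are $1+O(\eta\tau_1)$ on $[t',t]$, so that $\tau_1/2\leq t-t'\leq2\tau_1$ for small $\eta$. By \eqref{boundA}, $g$ solves the homogeneous equation on $[t',t]$ up to a source of size $C\eta$ in $L^1_2$.

Let $b$ be the homogeneous solution with $b(t')=g(t')$. Its fourth moment is bounded by Povzner's inequality. The classical stability estimate (see \cite{DiB}), which follows from $\jap{v'}^2+\jap{v'_*}^2=\jap v^2+\jap{v_*}^2$, reads
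$$\frac d{dt}\norm{g-b}_{L^1_2}\leq\int\abs{v-v_*}\abs{g-b}(v)\,(g+b)(v_*)\jap{v_*}^2dvdv_*+C\eta\leq C\norm{g-b}_{L^1_2}+C\eta.$$
With \eqref{LM} we obtain $\norm{g(t)-\mu}_{L^1_2}\leq Ce^{-c\tau_1}+Ce^{C\tau_1}\eta$. Replacing $\mu$ by $M_{\rho(t),\theta(t)}$ costs $O(\eta\tau_1)$. We interpolate with the fourth moment, and choose first $\tau_1$ large and then $\eta$ small. This proves \eqref{close}.

\bigskip
\textbf{Step 4: Conclusion.} We have $\|\hat A-M_{1/\rho,1/\theta}\|_{L^1_3}\leq C\norm{A-\mu}_l$. By \eqref{close}, there is thus a time $t_1$, independent of the small parameter $\eta$, after which $I_0(\hat g,\hat A)$ and $J(\hat g,\hat A)$ are within $c_1$ of their values at $(\mu,M_{1/\rho,1/\theta})$. On $[0,t_1]$ the point $(\rho,\theta)$ moves by $O(\eta)$, so it stays inside the quadrant if $\eta$ is small. After $t_1$, \eqref{margins} and \eqref{slow} show that $\rho$ increases, and that $\theta'>0$ whenever $\theta=\theta_1$. The point therefore never leaves the quadrant, and
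$$\forall t\geq t_1,\qquad\frac{d\rho}{dt}\geq\frac{\eta c_1}2\,\rho^2$$
as long as $g$ exists. Hence $T_b<\infty$. Since $a$ is global, Theorem \ref{theo:local} gives $\int_0^{T_b}\norm g_{L^1_1}dt=+\infty$. \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Construction of the obstacles}\label{sec:obstacles}

The \emph{ray} from $(x,\omega)\in\R^3\times\S^2$ is the backward billiard trajectory $(X(\lambda),W(\lambda))$, parametrised by length. Thus $(X,W)(0)=(x,\omega)$ and $X'=-W$. A ray is \emph{regular} on an interval if it has finitely many reflections there, all transversal and at smooth points of the boundary.

We shall use repeatedly the following consequence of the implicit function theorem. If a ray is regular on a compact interval, so are the nearby rays, and they have no more reflections. Their positions $X$ are uniformly close to that of the given ray, and so are their directions $W$ away from its reflection times.

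Recall $\Gamma$ from \eqref{data}. This section is devoted to the following theorem.

\begin{theorem}\label{theo:device}
There is an absolute constant $C_0$ such that the following holds. Let $q\neq p$, $d=\abs{p-q}$, $\eta\in(0,1)$ and $0<C_0\eps<\min\{1,d\}$. Let $\cN$ be the open $C_0\eps$-neighbourhood of $[q,p]$. There exist
\begin{itemize}
\item a finite disjoint union $\cK\subset\cN$ of obstacles, each of diameter at most $\eps$, with total area at most $\eps$, and an integer $N\geq1$;
\item finitely many non-empty open sets $\cU\subset(\cN\setminus\cK)\times\S^2$, each with a \emph{colour}, $a$ or $g$, and a \emph{label} $s_\cU\in[-1/\eps,d]$, one of which has colour $g$ and label at least $-2\eps$,
\end{itemize}
such that every ray from a set $\cU$ has the following properties for $0\leq\lambda\leq s_\cU+1/\eps$.
\begin{enumerate}
\item[(i)] It is regular, with at most $N$ reflections. The point $X(\lambda)$ is at distance less than $C_0\eps$ from $\Gamma(s_\cU-\lambda)$ for colour $a$, and from $p$ for colour $g$.
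\item[(ii)] There is a measurable function $\chi(\lambda)\in\{0,1\}$, with $\chi=0$ for colour $a$ and $\big|\int_0^\lambda(\chi-\eta)\big|\leq C_0\eps$ for colour $g$, and there is a set $\mathcal B$ of pairs $(\lambda,\omega')$ with
$$\forall\Lambda>0,\qquad\abs{\mathcal B\cap([0,\Lambda]\times\S^2)}\leq C_0\eps(1+\Lambda),$$
such that for $(\lambda,\omega')\notin\mathcal B$ the point $(X(\lambda),\omega')$ belongs to one of the sets, $\cU'$, where
\begin{itemize}
\item if $\chi(\lambda)=1$ and $\omega'\cdot W(\lambda)\leq0$, then $\cU'$ has colour $a$ and $s_{\cU'}\geq d-C_0\eps$;
\item otherwise $\cU'$ has the colour of $\cU$ and $\abs{s_{\cU'}-(s_\cU-\lambda)}\leq C_0\eps$.
\end{itemize}
\end{enumerate}
\end{theorem}

\subsection{A single pipe}

\begin{lemma}\label{lem:pipe}
Let $I=[y,y']$ be a segment, $e=(y'-y)/\abs I$ and $\omega^\sharp=2(\omega\cdot e)e-\omega$. Let $\cV$ be a neighbourhood of $I$, let $\cW$ be a neighbourhood of $(y,e)$ and let $\eps,\delta\in(0,1)$. Choose a type, \emph{closed} or \emph{open}.

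There are a solid torus $P\subset\cV$ with smooth boundary of area at most $\delta$, disjoint from the line through $I$, and a compact set $Z\subset I\times\{\abs{\omega\cdot e}\geq\eps/2\}$ of measure at least $(1-\eps)\abs I$, with the following property. The ray in $\R^3\setminus P$ from any $(x,\omega)\in Z$ is regular, and for some $\lambda_0\leq6\abs I/\eps$ it stays in $\cV$ on $[0,\lambda_0]$ and does not touch $P$ on $[\lambda_0,\infty)$. Moreover,
\begin{enumerate}
\item[$(+)$] if the type is closed or if $\omega\cdot e>0$, then $(X,W)(\lambda_0)\in\cW$;
\item[$(-)$] if the type is open and $\omega\cdot e<0$, then $\abs{X(\lambda_0)-y'}<\delta$ and $W(\lambda_0)\in\{\omega,\omega^\sharp\}$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Lemma \ref{lem:pipe}]
Let $z=(x-y)\cdot e$. For a small $\beta>0$, let $\phi$ be smooth and non-decreasing, with $\phi(\zeta)=1$ for $\zeta\leq0$ and $\phi(\zeta)=\beta\zeta$ for $\zeta\geq2/\beta$. For a small $r_0>0$, consider the surface of revolution around $I$ whose radius is
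$$r_0\,\phi(-z/r_0),\qquad-r_0\beta^{-2}\leq z\leq\abs I.$$
It is a cylinder around $I$, ending in a mouth which is part of a cone with apex $y$. For the closed type we add a flat lid at $z=\abs I$.

A ray starting on $I$ stays in a plane containing the axis, and is a trajectory of a planar billiard. The axis is a cross-section of this planar flow. So for almost every $(x,\omega)\in I\times\S^2$ the ray is regular and avoids the two end circles and the centre of the lid. We choose for $Z$ a compact set of such points, with $\abs{\omega\cdot e}\geq\eps/2$ and of the required measure.

A reflection on the cylinder preserves $W\cdot e$, and a reflection on the lid changes its sign. Since $\phi'\geq0$, no reflection on the lateral surface decreases $W\cdot e$. In case $(-)$ the ray thus crosses the plane $z=\abs I$ within distance $r_0$ of $y'$, with direction $\omega$ or $\omega^\sharp$, and never comes back. In case $(+)$ we have $W\cdot e\geq\eps/2$ after at most one reflection on the lid. The ray then leaves for good through the plane $z=-r_0\beta^{-2}$. In both cases the exit length $\lambda_0$ is at most $2(2\abs I+r_0\beta^{-2})/\eps$, which is at most $6\abs I/\eps$ for small $r_0$.

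The normals to the cone are orthogonal to $X-y$. Hence $\abs{(X-y)\times W}$ is preserved by reflections on the cone, as well as by free flight. It is at most $4r_0/\beta$ when the ray crosses $z=-2r_0/\beta$. At the exit $\abs{X-y}\geq r_0\beta^{-2}$, so the angle between $W$ and $y-X$ has sine at most $4\beta$. The vector $y-X$ makes an angle at most $\beta$ with $e$, and $W\cdot e>0$. Therefore $\abs{W(\lambda_0)-e}\leq C\beta$, while $\abs{X(\lambda_0)-y}\leq2r_0\beta^{-2}$. We choose $\beta$ and then $r_0$ so small that $(+)$ and $(-)$ hold, that the rays and the surface lie in the interior of $\cV$ up to the exit, and that the area is less than $\delta/4$.

The rays from $Z$ touch the surface only from the inside. By compactness they stay at a positive distance from the end circles and from the centre of the lid. Without affecting them, we can therefore drill a small hole at the centre of the lid, round off the edge of the lid, and thicken the surface outwards into a smooth solid torus of revolution $P$.
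\end{proof}

\subsection{Proof of Theorem \ref{theo:device}}

Put $L=1/\eps$. By taking $C_0$ large we may assume that $\eps$ is small. All the balls and pipes below are chosen so that their total area is at most $\eps$.

\bigskip
\textbf{Step 1: A chain along a polygonal line.} Let $\gamma:[-L,s_+]\to\R^3$ be an injective polygonal path, parametrised by length, which avoids the obstacles already built. Choose disjoint intervals $I_i=[s_i,s_i']$, $1\leq i\leq m$, in increasing order and of length at most $\eps^2$. We require that each lies in the interior of an edge, and that together they cover $[-L,s_+]$ up to a set of measure $\eps$. Give each of them a type.

At each corner of $\gamma$, put a small ball which touches $\gamma$ only there and reflects one edge into the next. Choose disjoint compact convex neighbourhoods $\cV_i$ of the segments $\gamma(I_i)$, of diameter at most $\eps$, which avoid the balls and the obstacles already built, and each of which meets $\gamma$ in one segment.

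We construct by induction pipes $P_i\subset\cV_i$ and numbers $\eps=\delta_0\geq\delta_1\geq\dots>0$. We say that a ray \emph{follows $\gamma$ from $s_i$ with delay $\lambda_0$} if it is regular on $[0,\lambda_0+s_i+L]$ and if, for all $s\in[-L,s_i]$ and $\lambda=\lambda_0+s_i-s$,
\begin{itemize}
\item $\abs{X(\lambda)-\gamma(s)}<\delta_{i-1}$;
\item when $s\in I_1\cup\dots\cup I_{i-1}$, there is no reflection at $\lambda$ and $\abs{W(\lambda)-\gamma'(s)}<\eps$.
\end{itemize}
This is an open condition on the starting point of the ray.

Assume that $P_j$ and $\delta_j$ are built for $j<i$. The path $\gamma$ does not touch these pipes, so run backwards it is a regular ray. There is thus a neighbourhood $\cW_i$ of $(\gamma(s_i),\gamma'(s_i))$ whose rays follow $\gamma$ from $s_i$ with delay $0$, avoid $\cV_j$ for $j>i$, and meet $\cV_i$ only along their first free flight. We apply Lemma \ref{lem:pipe} to $\gamma(I_i)$, $\cV_i$ and $\cW_i$, and obtain $P_i$ and $Z_i$. Let $Z_i^+$ be the part of $Z_i$ to which $(+)$ applies.

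In the presence of $P_i$, the rays from $Z_i^+$ follow $\gamma$ from $s_i$ with delay at most $6\eps$, and they avoid $\cV_j$ for $j>i$. By compactness, the same holds on an open neighbourhood $\cU_i^+$ of $Z_i^+$, with a bounded number of reflections. The pipes added later do not affect these rays. Finally we choose $\delta_i\leq\delta_{i-1}$ such that
\begin{equation}\label{nearby}
(y,\omega)\in Z_i^+\ \text{ and }\ \abs{x-y}<\delta_i\quad\Longrightarrow\quad(x,\omega)\in\cU_i^+.
\end{equation}

\bigskip
\textbf{Step 2: The first chain.} Take $s_+=d$. Let $\gamma=\Gamma$ on $[0,d]$, and let $\gamma([-L,0])$ be folded inside the ball of centre $q$ and radius $\eps$. All the pipes are closed. For $i<m$ we give $\cU_i^+$ the colour $a$ and the label $s_i$. The rays from these sets avoid $\cV_m$. We write $s_*=s_m$ and note that $s_*\geq d-2\eps$.

By Fubini's theorem, there is a point $x_0$ in the interior of $\gamma(I_m)$ such that $\{\omega:(x_0,\omega)\in Z_m\}$ has measure at least $1-\eps$. A ray from such an $(x_0,\omega)$ can pass again through $x_0$ only on its way back from the lid. This happens for at most countably many values of $\omega\cdot\gamma'(s_*)$. We remove a small open set of directions containing these, and use compactness. We obtain a compact set $\Theta\subset\S^2$ of measure at least $1-2\eps$ and an open ball $B_0\subset\cV_m\setminus P_m$ centred at $x_0$ such that $B_0\times\Theta\subset\cU_m^+$, and such that the rays from $B_0\times\Theta$, while they follow $\gamma$, do not come back to $B_0$ once they have left it.

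\bigskip
\textbf{Step 3: The second chain.} We apply Step 1 to a path $\tilde\gamma:[-L,0]\to B_0$, with all balls and neighbourhoods inside $B_0$. From now on $I_i$, $\cV_i$, $P_i$, $Z_i$ refer to this chain. Put $\chi_i=1$ for the open type and $\chi_i=0$ for the closed type. Choosing the types one after the other, we can ensure that
\begin{equation}\label{greedy}
\forall i,\qquad\Big|\sum_{j\leq i}(\chi_j-\eta)\abs{I_j}\Big|\leq\eps^2.
\end{equation}
The sets $\cU_i^+$ receive the colour $g$ and the label $s_i$. The last label is at least $-2\eps$.

The open pipes need an addition to Step 1. Almost every half-line $\{\tilde\gamma(s_i')-\lambda\omega:\lambda>0\}$ misses $\tilde\gamma$. For each open index $i$, we first choose a compact set $\Theta_i\subset\Theta$ of such directions, of measure at least $1-5\eps$, invariant under the map $\omega\mapsto\omega^\sharp$ associated with $\tilde\gamma(I_i)$. We then take the balls and the sets $\cV_j$, $j\neq i$, so small that they are at a positive distance from these half-lines. In Lemma \ref{lem:pipe} we take $\delta$ smaller than this distance.

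Let $Z_i^-$ be the set of $(x,\omega)\in Z_i$ to which $(-)$ applies and such that $\omega\in\Theta_i$. A ray from $Z_i^-$ leaves $P_i$ with a direction in $\Theta$, and then leaves $B_0$ without meeting the balls or any $\cV_j$, $j\neq i$. By Step 2 it follows the \emph{first} path $\gamma$ from $s_*$, with delay at most $12\eps$. These properties persist on an open neighbourhood $\cU_i^-$ of $Z_i^-$, with a bounded number of reflections. We give $\cU_i^-$ the colour $a$ and the label $s_*$. Before building $P_{i+1}$, we decrease $\delta_i$ so that \eqref{nearby} also holds for $Z_i^-$ and $\cU_i^-$.

\bigskip
\textbf{Step 4: Verification.} Let $\cK$ be the union of all balls and pipes. A ray from a coloured set $\cU$ follows one of the two paths, say $\bar\gamma$, from the point $s_i=s_\cU$ with a delay $\lambda_0\leq12\eps$. This gives (i).

For $\lambda\geq\lambda_0$ put $s=s_\cU+\lambda_0-\lambda$. We set $\chi(\lambda)=1$ if $\lambda>\lambda_0$ and $s$ lies in an interval of open type, and $\chi(\lambda)=0$ otherwise. The bound on $\int(\chi-\eta)$ follows from \eqref{greedy}. Suppose that $s\in I_j$ with $j<i$, and that $(\bar\gamma(s),\omega')\in Z_j^\pm$. Since $\abs{X(\lambda)-\bar\gamma(s)}<\delta_{i-1}\leq\delta_j$, we have $(X(\lambda),\omega')\in\cU_j^\pm$ by \eqref{nearby}. This set has the colour and label required in (ii), provided that $\omega'\cdot W(\lambda)$ and $\omega'\cdot\bar\gamma'(s)$ have the same sign.

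We put all the other pairs $(\lambda,\omega')$ in $\mathcal B$. The delay and the gaps between the intervals account for a measure at most $13\eps$. The complement of $Z_j^+\cup Z_j^-$ (of $Z_j^+$ for a closed pipe) has measure at most $6\eps\abs{I_j}$. For each $\lambda$, the signs differ on a set of directions of measure at most $C\eps$. This proves (ii). \qed

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Comparison of the Boltzmann equation with the reduced system}\label{sec:comparison}

Fix $q\neq p$ and $\eta\in(0,1)$, and let $\eps_n\to0$ and $z_n\to0$. We denote by $\cK_n$ and $\cN_n$ the sets given by Theorem \ref{theo:device} for $\eps_n$, translated by $z_n$, and by $N_n$ the corresponding integer. Let $F_0\geq0$ be continuous on $S\times\R^3$, where the compact set $S$ contains $[q,p]$ and all the $\cN_n\setminus\cK_n$. We assume that $\norm{F_0}_k<\infty$ and that $F_0(x,\cdot)$ is radial for $x\in[q,p]$. Since $l<k$, the map $x\mapsto F_0(x,\cdot)$ is uniformly continuous for $\norm\cdot_l$.

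\begin{theorem}\label{theo:comparison}
For each $n$, let $F_n$ be a solution of \eqref{BE} and \eqref{MBC} on $[0,T]$, in a domain whose intersection with $\cN_n$ is $\cN_n\setminus\cK_n$. Assume that $F_n(0)=F_0$ on this set, that $\alpha\leq\eps_n/N_n$ on $\partial\cK_n$, and that $\norm{F_n(t)}_k\leq K$ on $[0,T]$. If the solution $(a,g)$ of \eqref{eqa}--\eqref{data} exists on $[0,T]$, then $g(t,v)\leq K\jap v^{-k}$ almost everywhere in $[0,T]\times\R^3$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{theo:comparison}]
We drop the index $n$. Let $K'$ be a common bound for $F$, $a$ and $g$ in the norm $\norm\cdot_k$. For a set $\cU$ of Theorem \ref{theo:device}, let $G_\cU(t,v)$ be $a(t,s_\cU,v)$ or $g(t,v)$, according to the colour of $\cU$. The weight $\psi(s)=\min\{1,1+\eps s\}$ vanishes at the inlet of the chains, where nothing is known about $F$. We define
$$\mathcal E(t)=\max_\cU\ \psi(s_\cU)\,\esssup\Big\{\jap v^l\abs{F(t',x,v)-G_\cU(t',v)}:\ t'\leq t,\ \Big(x,\frac v{\abs v}\Big)\in\cU,\ \abs v\geq\sqrt\eps\Big\}.$$
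It suffices to prove that $\mathcal E(T)\to0$. Indeed, one of the open sets has colour $g$ and weight $\psi\geq1/2$, and $g$ is radial.

Fix $R\geq1$. Below, $o(1)$ denotes a quantity that tends to $0$ as $n\to\infty$ for fixed $R$, uniformly in all the other variables. The constants $C$ depend on $K'$ but not on $R$.

The velocities $\abs v>R$ contribute at most $2K'R^{-2}$ to $\mathcal E$. The sets with $s_\cU+1/\eps<RT$ contribute $o(1)$, because $\psi(s_\cU)\leq\eps RT$. We therefore fix $\cU$ with $s_\cU+1/\eps\geq RT$, and a point $(t,x,v)$ with $(x,v/r)\in\cU$ and $r=\abs v\in[\sqrt\eps,R]$. For $0\leq\tau\leq t$ we put
$$\lambda=r(t-\tau),\qquad v_\tau=rW(\lambda),\qquad F^\tau=F(\tau,X(\lambda),\cdot).$$
The billiard flow preserves null sets. So for almost every such $(t,x,v)$, the equation holds along this trajectory, and the essential bounds defining $K'$ and $\mathcal E(\tau)$ apply to $F^\tau(u)$ for almost every $(\tau,u)$.

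\bigskip
\textbf{Step 1: The two equations along the trajectory.} At a reflection, $F$ jumps by at most $C\alpha$. By (i) the sum of the jumps is $O(\eps)$, so that
\begin{equation}\label{alongF}
F^\tau(v_\tau)=F^0(v_0)+\int_0^\tau Q(F^{\tau'},F^{\tau'})(v_{\tau'})\,d\tau'+o(1).
\end{equation}
We now define a model $f^\tau$ for the gas met at time $\tau$. For colour $a$, let $f^\tau=a(\tau,s_\cU-\lambda,\cdot)$. For colour $g$, let $f^\tau=g(\tau,\cdot)$ if $\chi(\lambda)=0$, and
$$f^\tau(u)=g(\tau,u)\one_{\{u\cdot v_\tau>0\}}+a(\tau,d,u)\one_{\{u\cdot v_\tau\leq0\}}\qquad\text{if }\chi(\lambda)=1.$$
In all cases $f^t(v)=G_\cU(t,v)$. By (i) and the uniform continuity of $F_0$, we have $f^0(v_0)=F^0(v_0)+o(1)$. We claim that
\begin{equation}\label{alongf}
f^\tau(v_\tau)=f^0(v_0)+\int_0^\tau Q(f^{\tau'},f^{\tau'})(v_{\tau'})\,d\tau'+o(1).
\end{equation}
For colour $a$ this is exactly \eqref{eqa}. For colour $g$, the error is $\int_0^\tau(\eta-\chi)Y\,d\tau'$, where $Y$ is the value at speed $r$ of the radial function $\cA(g,a(\cdot,d,\cdot))-Q(g,g)$. By Corollary \ref{cor:continuity} and \eqref{Q3}, the functions $Y$ are bounded and equicontinuous in time, uniformly in $r\leq R$. By (ii), the integral of $\eta-\chi$ over any time interval is at most $2C_0\eps/r\leq2C_0\sqrt\eps$ in absolute value. Approximating $Y$ by step functions proves the claim.

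\bigskip
\textbf{Step 2: The gas met along the trajectory.} Write $F^\tau-f^\tau=H_1+H_2$, where $H_2$ is the restriction to the velocities $u$ such that $\abs u<\sqrt\eps$ or $(\lambda,u/\abs u)\in\mathcal B$. In the variables $(\tau,\omega')$, the set $\mathcal B$ has measure at most $C_0\eps(1+rT)/r=o(1)$. Hence $\int_0^t\norm{H_2}_{L^1}d\tau=o(1)$.

For any other $u$, the point $(X(\lambda),u/\abs u)$ belongs to a set $\cU'$ described in (ii). By the choice of $f^\tau$ and Corollary \ref{cor:continuity}, we have $\jap u^l\abs{G_{\cU'}(\tau,u)-f^\tau(u)}=o(1)$. Moreover $\psi(s_\cU)\leq\psi(s_{\cU'})+o(1)$, since either $\psi(s_{\cU'})=1$ or $\abs{s_{\cU'}-s_\cU}\leq RT+1$. Therefore
\begin{equation}\label{H1}
\psi(s_\cU)\norm{H_1}_l\leq\mathcal E(\tau)+o(1).
\end{equation}

\bigskip
\textbf{Step 3: The Gr\"onwall argument.} Let $D(\tau)$ be the difference of the integrals in \eqref{alongF} and \eqref{alongf}. Then $D(0)=0$ and $(F^\tau-f^\tau)(v_\tau)=D(\tau)+o(1)$. We use \eqref{difference} with $G=F^\tau$ and $\tilde G=f^\tau$. Since $\bar\nu(v_\tau)\leq CR$, we get
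$$D'+\bar\nu(v_\tau)D=\cS(H_1)(v_\tau)+\cS(H_2)(v_\tau)+o(1).$$
By \eqref{Q3} and Step 2, the time integral of $\abs{\cS(H_2)(v_\tau)}$ is $o(1)$. We treat $\cS(H_1)$ with \eqref{boundS}, \eqref{H1} and \eqref{absorb}, and obtain
$$\psi(s_\cU)\jap v^l\abs{D(t)}\leq\frac23\mathcal E(t)+C\int_0^t\mathcal E(\tau)\,d\tau+o(1).$$
We take the supremum and add the contributions set aside at the beginning:
$$\frac13\mathcal E(t)\leq2K'R^{-2}+o(1)+C\int_0^t\mathcal E(\tau)\,d\tau.$$
Gr\"onwall's lemma yields $\limsup_n\mathcal E(T)\leq Ce^{CT}R^{-2}$. Since $R$ is arbitrary, the proof is complete.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Blow-up for the full nonlinear equation}\label{sec:conclusion}

We now assemble the domain and prove Theorems \ref{theo:main} and \ref{theo:maxwell}.

\subsection{Definition of the domain}

Let $\mathcal D$ be a countable dense subset of $\Sigma$. Let $(q_n,p_n,\eta_n)_{n\geq1}$ be a sequence in which every triple with $q\neq p$ in $\mathcal D$ and $\eta\in\{1/2,1/3,\dots\}$ appears infinitely often. Let $z\neq0$ be orthogonal to $\Sigma$, with $\abs z$ smaller than $\eps_0$ and than the distance from $\Sigma$ to $\partial\Omega_0$. Put $z_n=2^{-n}z$ and choose $\eps_n>0$ with
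$$C_0\eps_n<\min\{1,\ \abs{p_n-q_n},\ \abs{z_n}/4\}.$$
We apply Theorem \ref{theo:device} to $(q_n,p_n,\eta_n,\eps_n)$ and translate by $z_n$. This defines $\cK_n\subset\cN_n$ and $N_n$. We set $\alpha_n=\min_{j\leq n}\eps_j/N_j$.

The sets $\cN_n$ are pairwise disjoint, contained in $\Omega_0\setminus\Sigma$, and accumulate only on $\Sigma$. The bounds on the distance to $\Sigma$ and on the area are clear. The set $\Omega$ is open. It is also connected: a path in $\Omega_0\setminus\Sigma$ meets finitely many obstacles, and it can be diverted around each of them since their boundaries are connected. Point $(1)$ of Theorem \ref{theo:main} is contained in Theorem \ref{theo:local}.

Every $x\in\Sigma$ is a limit of obstacles whose diameters tend to $0$, and every unit vector is normal to each obstacle at some point. If $F_0\in\mathcal X_k$, then \eqref{SR} and continuity show that $F_0(x,\cdot)$ is invariant under all reflections. It is therefore radial for $x\in\Sigma$. We denote its density and temperature by $\rho_0(x)$ and $\theta_0(x)$.

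\subsection{A criterion for blow-up}

We say that $F_0\in\mathcal X_k$ satisfies (H) if there is $x_0\in\Sigma$ such that $\rho_0(x_0)>0$ and every neighbourhood of $x_0$ in $\Sigma$ contains points $p$ and $q$ with
$$\rho_0(p)>\rho_0(q)\qquad\text{and}\qquad\theta_0(p)\geq\theta_0(q).$$

\begin{prop}\label{prop:criterion}
A datum satisfying \textup{(H)} has a neighbourhood in $\mathcal X_k$ in which every $F_0$ has the following property. There is $T_b<\infty$ such that \eqref{BE} with \eqref{MBC} has no solution in $\Omega$ on $[0,T_b]$, whenever $\alpha\leq\alpha_n$ on each $\partial\cK_n$. In particular $T^*\leq T_b$.
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:criterion}]
Suppose first that $F_0$ satisfies (H). Take $\delta_0$ from Theorem \ref{theo:reduced}, with $b_0=F_0(x_0,\cdot)$ and $K=\norm{F_0}_k+1$. For suitable $p$ and $q$ close to $x_0$, the data \eqref{data} satisfy \eqref{conda} and \eqref{condg}. These conditions are open in $(q,p,F_0)$. We may thus take $p$ and $q$ in $\mathcal D$, and the conditions hold for all data in a neighbourhood.

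Let $F_0$ be any datum in this neighbourhood. Choose $\eta$ in $\{1/2,1/3,\dots\}$ so small that the reduced solution has a finite lifespan $T_b$. Suppose that a solution $F$ exists on $[0,T_b]$, and let $K_1$ bound $\norm F_k$. For any $T<T_b$ we apply Theorem \ref{theo:comparison}, with $F_n=F$, along the indices $n$ such that $(q_n,p_n,\eta_n)=(q,p,\eta)$. We find $g\leq K_1\jap v^{-k}$ almost everywhere on $[0,T_b)\times\R^3$. This contradicts $\int_0^{T_b}\norm g_{L^1_1}dt=+\infty$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{theo:main}]
A continuous function which is not constant on $\Sigma$ fails to be locally constant at some point. The data of point $(2)$ have $\theta_0=1$, so they satisfy (H).

By Proposition \ref{prop:criterion}, it remains to show that the data satisfying (H) are dense. Let $F_0\in\mathcal X_k$ and $\delta>0$. After adding $\delta\mu$, we may assume that $\rho_0>0$. Fix $x_0\in\Sigma$ and $\theta'>\theta_0(x_0)$. Let $\varpi$ be a continuous and strictly increasing modulus of continuity for $(\rho_0,\theta_0)$ on $\Sigma$. The function
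$$F_0(x,v)+\min\Big\{\delta,\sqrt{\varpi(\abs{x-x_0})}\Big\}M_{1,\theta'}(v)$$
belongs to $\mathcal X_k$ and is within $\delta\norm{M_{1,\theta'}}_k$ of $F_0$. At every $p\in\Sigma\setminus\{x_0\}$ close enough to $x_0$, its density and its temperature are strictly larger than at $x_0$. It therefore satisfies (H) with $q=x_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:maxwell}]
Let $(q,p,\eta)$ and $T=T_b$ be as in the proof of Proposition \ref{prop:criterion}, which contains point $(1)$. Suppose that point $(2)$ fails for some $K$. Then for infinitely many $n$ there is a solution in $\Omega_n$ on $[0,T_b]$, with $\alpha\leq\alpha_n$, which is bounded by $K$. Let $j(n)$ be the largest $j\leq n$ such that $(q_j,p_j,\eta_j)=(q,p,\eta)$. Then $j(n)\to\infty$ and $\alpha\leq\eps_{j(n)}/N_{j(n)}$. Theorem \ref{theo:comparison}, applied to the sets $\cK_{j(n)}$, gives $g\leq K\jap v^{-k}$ almost everywhere before $T_b$. This is the same contradiction as before.
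\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\end{document}
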